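\documentclass[12pt]{amsart}
\usepackage{amssymb, hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\reals}{{\bf R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lsp}{\operatorname{Lsp}}
\newcommand{\tM}{\widetilde M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title[Gaps in the length spectrum]
{On gaps in the length spectrum: analytic metrics and extremal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C22, 37D40; Secondary 37C20, 37C27, 53C24}

\begin{abstract}
We prove that for almost every real analytic negatively curved metric on a closed manifold, distinct lengths of closed geodesics of size at most $l$ differ by at least $e^{-Cl\log l}$. A bound of the same type holds for all integer linear forms in the lengths. In contrast, a topologically generic analytic metric has arbitrarily small gaps, as was expected by Dolgopyat and Jakobson. We also determine the negatively curved surfaces with the widest gaps. If $h$ is the topological entropy, then the gaps are bounded below by $ce^{-hl/2}$ exactly when the curvature is constant and the surface is derived from a quaternion algebra.
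\end{abstract}

\maketitle

\section{Introduction: separation of lengths in variable curvature}

Let $M$ be a closed negatively curved manifold. Let $\Lsp(M)$ be the set of lengths of its closed geodesics, iterates included. The number of closed geodesics of length at most $l$ grows exponentially, at a rate equal to the topological entropy $h$ of the geodesic flow \cite{Ma}. So the best lower bound for the gaps that one can hope for has the form
\begin{equation}\label{separation}
|l_2-l_1|>ce^{-\beta\max(l_1,l_2)},\qquad l_1\ne l_2\in\Lsp(M).
\end{equation}

Dolgopyat and Jakobson \cite{DJ} proved \eqref{separation} for hyperbolic manifolds defined over $\overline{\bf Q}$. They showed that a topologically generic $C^r$ metric admits no lower bound of any prescribed form. For almost every hyperbolic surface they obtained the bound $ce^{-Cl^2}$. They asked whether the result on small gaps survives in the analytic category, and whether the gaps can be bounded below for prevalent metrics \cite[Section 6, Problems (2), (3)]{DJ}.

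In finite smoothness, Schenck \cite{Sch} proved that \eqref{separation} holds for a dense set of metrics. Recently Drach and Kaloshin \cite{DK} proved that it is prevalent among $C^k$ metrics for large $k$. The condition has also found an application: DeWitt, Durham, Marshall Reber and O'Hare \cite{DDMO} showed that it implies local rigidity of the unmarked length spectrum.

These genericity results say nothing about analytic metrics, which form a negligible subset of the $C^k$ metrics. The difficulty is the following. Two closed geodesics of length $l$ may stay $e^{-cl}$ close to each other along their whole extent. A bump function separating them has exponentially large $C^k$ norm, which is acceptable for \eqref{separation}. An analytic imitation of such a bump has doubly exponentially large norm.

Our main result, Theorem \ref{ThAE}, shows that almost every analytic metric, in any dimension, nevertheless satisfies
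\begin{equation}\label{almostexp}
|l_2-l_1|>ce^{-Cl\log(2+l)},\qquad l_1\neq l_2\in\Lsp(M),\quad l=\max(l_1,l_2).
\end{equation}
More generally, it gives a lower bound for every nontrivial integer linear form in the primitive lengths. The estimate \eqref{almostexp} falls short of \eqref{separation} by a logarithm in the exponent, and we do not know how to remove it. In Theorem \ref{ThBaire} we show that arbitrarily small gaps are topologically generic among analytic metrics. Thus both questions of \cite{DJ} have a positive answer in the analytic category.

The main ingredient is a deterministic estimate, Proposition \ref{PrPoly}. In any collection of closed geodesics of total length $L$, one geodesic can be separated from all the others by a polynomial of degree $O(L\log L)$. The reason is that a large number of strands cannot run together for a long time unless they coincide. This is a geometric relative of the critical factorization theorem for words \cite[Chapter 8]{Lo}. The idea of perturbing by a product which vanishes on the other pieces of the orbits goes back to the interpolation method of Kaloshin and Hunt \cite{KH}.

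In Section \ref{ScWide} we turn to the opposite question of how wide the gaps can be. Bogachev \cite{Bog} proved that a hyperbolic surface satisfies \eqref{separation} with $\beta=1/2$ if and only if it is derived from a quaternion algebra. We show that there are no further examples in variable curvature (Theorem \ref{ThWide} and Corollary \ref{CrWide}). We also show that the bounded clustering property of Luo and Sarnak \cite{LS} forces constant curvature.

Throughout, $M$ is connected, $\tM$ is its universal cover and $\Gamma=\pi_1(M)$. Closed geodesics are unoriented, and we identify them with the corresponding free homotopy classes. We use the following standard facts about negative curvature.
\begin{itemize}
\item The closed geodesic in a class $\gamma$ is the shortest loop in that class, and its length $\ell_g(\gamma)$ depends smoothly on the metric $g$.
\item The group $\Gamma$ is torsion free. Each nontrivial element preserves exactly one geodesic of $\tM$, called its axis.
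\item Two axes with a common endpoint coincide.
\end{itemize}
The letters $C$ and $c$ denote positive constants which may change from line to line.

\section{Lower bounds for almost every analytic metric}\label{ScAE}

\subsection{Statement of the result.}
Let $M$ be a closed real analytic manifold. Embed it analytically into the ball $\{|x|\le 1/2\}\subset\reals^N$ \cite{Gr}, and let $q$ be the metric induced from $\reals^N$. Fix $0<\theta<1$.

Let $\Omega$ be the set of families $\xi=(\xi_\alpha)$ with $\xi_\alpha\in[-1,1]$, indexed by the multi-indices $\alpha$ in $N$ variables. Equip $\Omega$ with the product topology and the product $\bf P$ of the uniform probability measures. Given a real analytic symmetric $2$-tensor $g$ on $M$, put
$$ g_\xi=g+\varphi_\xi\, q,\qquad \varphi_\xi(x)=\sum_\alpha \xi_\alpha\theta^{|\alpha|+1}x^\alpha .$$
If $g$ is a negatively curved metric and $\theta$ is small, then every $g_\xi$ is a negatively curved analytic metric close to $g$.

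\begin{theorem}\label{ThAE}
For almost every $\xi$ such that $g_\xi$ is a negatively curved metric, there is a constant $C$ with the following property. For any $m\geq 1$, any distinct primitive closed geodesics $\gamma_1,\dots,\gamma_m$ of $g_\xi$ and any nonzero integers $n_1,\dots,n_m$,
$$ \Big|\sum_{j=1}^m n_j\ell_{g_\xi}(\gamma_j)\Big|\ge e^{-CB}, $$
where
\begin{equation}\label{DefB}
B=L\log L+\sum_{j=1}^m\log|n_j|,\qquad L=2+\sum_{j=1}^m\ell_{g_\xi}(\gamma_j).
\end{equation}
\end{theorem}

Taking $m\le 2$ we obtain

\begin{corollary}
For almost every such $\xi$ the primitive length spectrum of $g_\xi$ is simple and \eqref{almostexp} holds.
\end{corollary}

\begin{remark}\label{RmSpace}
Let $U$ be a connected, relatively compact neighborhood of $M$ in a complexification, such that the embedding extends holomorphically to a neighborhood of $\overline U$. Let $\cB$ be the Banach space of symmetric $2$-tensors on $M$ which have a bounded holomorphic extension to $U$. Let $\cN\subset\cB$ be the open set of negatively curved metrics.

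For small $\theta$ the map $\xi\mapsto\varphi_\xi q$ is continuous from $\Omega$ to $\cB$. So it carries $\bf P$ to a compactly supported measure on $\cB$. Since $g$ is arbitrary in Theorem \ref{ThAE}, its conclusion is prevalent in $\cN$ in the sense of \cite{HSY}.
\end{remark}

A \emph{box} is a product $Q=\prod_\alpha I_\alpha\subset\Omega$ of closed intervals, all but finitely many of which equal $[-1,1]$. The set of $\xi$ for which $g_\xi$ is a negatively curved metric is open, so it is a countable union of boxes. Fix one such box $Q$.

The metrics $g_\xi$, $\xi\in Q$, form a compact family in the $C^\infty$ topology, and they have uniformly bounded holomorphic extensions to a fixed neighborhood of $M$. In this section and the next, constants depend only on $g$, $\theta$, $Q$ and the embedding.

Theorem \ref{ThAE} is deduced from the following estimate, which is proved in Section \ref{ScPoly}.

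\begin{prop}\label{PrPoly}
There is a constant $C$ with the following property. Let $\xi\in Q$, let $\gamma_1,\dots,\gamma_m$ be distinct primitive closed geodesics of $g_\xi$, and let $L$ be as in \eqref{DefB}. Then there is an index $i$ such that for every integer $D\ge CL\log L$ there is a real polynomial $P$ on $\reals^N$ satisfying

(a) $\deg P\le CD$, and $|P|\le C^D$ on the unit polydisc of ${\bf C}^N$;

(b) $|P|\le 2^{1-D}$ on $\gamma_j$ for all $j\ne i$;

(c) $\displaystyle\int_{\gamma_i}P^2\,ds\ge D^{-1}e^{-CL\log L}$.
\end{prop}

\subsection{Proof of Theorem \ref{ThAE}.}
Fix distinct primitive classes $\gamma_j$ and nonzero integers $n_j$, and consider on $Q$ the function
$$ f(\xi)=\sum_j n_j\ell_{g_\xi}(\gamma_j).$$
Define $L$ and $B$ by \eqref{DefB}, using one fixed reference metric from the box. Passing to another metric of the box changes them by a bounded factor. Note that $B\ge1$ and
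\begin{equation}\label{EqTotal}
\sum_j|n_j|\ell_{g_\xi}(\gamma_j)\le Ce^B .
\end{equation}

\begin{lemma}\label{LmGrad}
For every $\xi\in Q$ there is $\alpha$ with $|\alpha|\le CB$ such that
$$|\partial f/\partial\xi_\alpha|\ge e^{-CB}.$$
\end{lemma}

\begin{proof}
By the first variation formula, the derivative of $\sum_j n_j\ell(\gamma_j)$ at $g_\xi$ in the direction $\varphi q$ equals
$$ \Lambda(\varphi)=\frac12\sum_j n_j\int_{\gamma_j}\varphi\; q(\dot\gamma_j,\dot\gamma_j)\,ds .$$
The weight $q(\dot\gamma_j,\dot\gamma_j)$ lies between two positive constants. Apply Proposition \ref{PrPoly} with $D=\lceil KB\rceil$, where $K$ is a large constant. By (b), (c) and \eqref{EqTotal},
$$ |\Lambda(P^2)|\ge cD^{-1}e^{-CB}-Ce^B4^{-D}, $$
with constants independent of $K$. Fix $K$ so large that the second term is at most half of the first.

By (a) and the Cauchy estimates, $P^2$ is a combination of at most $(CB)^N$ monomials of degree at most $CB$, with coefficients at most $e^{CB}$. Hence $|\Lambda(x^\alpha)|\ge e^{-CB}$ for one of these monomials. It remains to observe that $\partial f/\partial\xi_\alpha=\theta^{|\alpha|+1}\Lambda(x^\alpha)$.
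\end{proof}

\begin{lemma}\label{LmSub}
For every $\alpha$, every $\delta>0$ and every $0<\eta\le1$,
$$ {\bf P}\big(\xi\in Q:\ |f|<\delta,\ |\partial f/\partial\xi_\alpha|\ge\eta\big)\le Ce^B\delta\eta^{-2}. $$
\end{lemma}

\begin{proof}
Freeze all the coordinates except $t=\xi_\alpha\in I_\alpha$. The metric is an affine function of $t$, so the length of any fixed loop is concave in $t$. Therefore $\ell_{g_\xi}(\gamma_j)$, being an infimum of such lengths, is concave as well. Its derivative is continuous, monotone, and bounded by $C\ell_{g_\xi}(\gamma_j)$. By \eqref{EqTotal}, the total variation of $f'$ on $I_\alpha$ is at most $Ce^B$.

Divide $I_\alpha$ into at most $Ce^B/\eta$ intervals on each of which $f'$ oscillates by at most $\eta/2$. If one of them contains a point where $|f'|\ge\eta$, then $|f'|\ge\eta/2$ on all of it. The part of that interval where $|f|<\delta$ then has length at most $4\delta/\eta$. Summing over the intervals and applying Fubini's theorem gives the result.
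\end{proof}

The two lemmas together show that
$$ {\bf P}(\xi\in Q:\ |f(\xi)|<\delta)\le e^{C_0B}\delta $$
for some constant $C_0$ and all $\delta>0$. In particular, $f\neq0$ almost everywhere.

Let $s$ be larger than the entropy of the reference metric, and let $\ell$ be its length function. Take $\delta=e^{-C_1B}$, with $C_1$ so large that
$$e^{(C_0-C_1)B}\le\prod_j e^{-s\ell(\gamma_j)}|n_j|^{-2}.$$
The sum of the right hand side over all linear forms is at most
$$ \prod_{\gamma\text{ primitive}}\Big(1+e^{-s\ell(\gamma)}\sum_{n\ne0}n^{-2}\Big)<\infty .$$
By the Borel--Cantelli Lemma, for almost every $\xi\in Q$ the inequality $|f(\xi)|\ge e^{-C_1B}$ fails for only finitely many forms. Almost surely none of these forms vanishes at $\xi$, so they can be absorbed by increasing the constant. \qed

\section{Separating closed geodesics by polynomials}\label{ScPoly}

This section contains the proof of Proposition \ref{PrPoly}. We work with the metric $g_\xi$ and write $\phi_t$ for the geodesic flow. We first find a strand which is far from the other strands in phase space. Next we find a point on it which is far from them in $M$. Then we construct the polynomial.

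\subsection{An isolated strand.}
Let $\cL$ be the set of lifts of $\gamma_1,\dots,\gamma_m$ to $\tM$, taken with both orientations. Fix $\sigma_0\in\cL$ and a point $o\in\sigma_0$. For an oriented geodesic $\sigma$, let $v(\sigma)$ be its unit tangent vector at the point closest to $o$. Put
$$d(\sigma,\tau)=\dist(v(\sigma),v(\tau)),$$
where the distance is taken in the Sasaki metric. We use three elementary facts about the ball $B(o,10)$.

(i) At most $CL$ elements of $\cL$ meet this ball. Indeed, each of them has an arc of length $1$ in $B(o,11)$, and that ball covers $M$ with bounded multiplicity.

(ii) If unit vectors $w,w'$ based in the ball are tangent to $\sigma,\tau$, then $d(\sigma,\tau)\le C\dist(w,w')$. Indeed, $\dist(o,\cdot)^2$ is smooth and strictly convex along geodesics, so $v(\sigma)$ is a smooth function of $w$.

(iii) The two orientations of a geodesic meeting the ball are at $d$-distance at least $c$.

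Recall also that $\phi_t$ expands distances by at most $e^{C|t|}$.

\begin{lemma}\label{LmStrand}
There is $\sigma_*\in\cL$ such that $d(\sigma_*,\sigma_0)\le1/2$ and
$$ \sum_{\tau\in\cL\setminus\{\sigma_*\}}\log^+\frac1{d(\tau,\sigma_*)}\le CL\log L .$$
\end{lemma}

\begin{proof}
Write $\cL(\sigma,r)=\{\tau\in\cL: d(\tau,\sigma)\le r\}$. We construct nested sets $\cL_i=\cL(\sigma_i,r_i)$ of cardinality $k_i$, starting from $\sigma_0$ and $r_0=1$. By (i), $k_0\le CL$. As long as $k_i\ge2$ we put
$$ r_{i+1}=r_ie^{-KL/k_i},$$
where $K$ is a large constant. Since $L/k_i\ge c$, the ratio $r_{i+1}/r_i$ is as small as we wish when $K$ is large.

We claim that there is $\sigma_{i+1}\in Z:=\cL(\sigma_i,r_i/4)$ such that
\begin{equation}\label{EqHalf}
k_{i+1}\le k_i/2 .
\end{equation}
Suppose first that two elements of $Z$ are more than $2r_{i+1}$ apart. The balls of radius $r_{i+1}$ around them are disjoint subsets of $\cL_i$, so one of these elements satisfies \eqref{EqHalf}. Next, if $|Z|\le k_i/2$, then we can take $\sigma_{i+1}=\sigma_i$. It remains to rule out the case
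\begin{equation}\label{EqCluster}
\operatorname{diam}Z\le2r_{i+1},\qquad |Z|>k_i/2\ge1 .
\end{equation}

The vectors $v(\sigma)$, $\sigma\in Z$, project to $|Z|$ points, counted with multiplicity, on a union of closed orbits of total length at most $2L$. Each of these points is followed along its orbit by a next one, which may be the same point after a full turn. The time intervals between consecutive points add up to at most $2L$. Hence there are $\sigma,\sigma'\in Z$, an element $u\in\Gamma$ and a time $0\le t\le 4L/k_i$ such that
$$ u\,\phi_t v(\sigma)=v(\sigma'), $$
and either $\sigma\ne\sigma'$ or $t>0$. In both cases $u\ne1$.

Let $\tau\in Z$. The vector $u\phi_tv(\tau)$ is tangent to $u\tau\in\cL$ and lies within $2e^{Ct}r_{i+1}$ of $v(\sigma')$. By (ii),
$$ d(u\tau,\sigma_i)\le d(u\tau,\sigma')+d(\sigma',\sigma_i)\le Ce^{4CL/k_i}r_{i+1}\le r_i/4, $$
provided that $K$ is large. Thus $uZ\subset Z$.

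Since $Z$ is finite, some power $u^j\ne1$ preserves every element of $Z$. So all the elements of $Z$ are orientations of the axis of $u^j$. By (iii) and the bound on the diameter, $|Z|=1$. This contradicts \eqref{EqCluster} and proves the claim.

By \eqref{EqHalf} the construction stops after $I\le\log_2k_0\le C\log L$ steps, with $k_I=1$. Put $\sigma_*=\sigma_I$. For all $i$ we have $d(\sigma_*,\sigma_i)\le\sum_{j\ge i}r_j/4\le r_i/2$. So every $\tau\notin\cL_i$ satisfies $d(\tau,\sigma_*)\ge r_i/2$. Using \eqref{EqHalf} once more, we get
$$ \log\frac1{r_{i+1}}=KL\sum_{j\le i}\frac1{k_j}\le\frac{2KL}{k_i}.$$
Hence the elements of $\cL_i\setminus\cL_{i+1}$ contribute at most $k_i(2KL/k_i+\log2)\le CL$ to the sum in the lemma. By (i), the elements outside $\cL_0$ also contribute at most $CL$. Summing over $i<I$ completes the proof.
\end{proof}

\subsection{An isolated point.}
From now on the lifts are unoriented.

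\begin{lemma}\label{LmPoint}
There is a point $\tilde p\in\sigma_*$ such that
$$ \sum_{\tau\ne\sigma_*}\log^+\frac1{\dist(\tilde p,\tau)}\le CL\log L .$$
\end{lemma}

\begin{proof}
Parametrize $\sigma_*$ by arc length so that $\dot\sigma_*(0)=v(\sigma_*)$. We look for $\tilde p$ in $\sigma_*([0,1])$. Only the lifts passing within distance $1$ of this segment matter, and there are at most $CL$ of them. For such a lift $\tau\neq\sigma_*$, let $d_\tau$ be the minimum of $d(\tau,\sigma_*)$ over the two orientations of $\tau$. Then $0<d_\tau\le C$.

Let $\eps\le1$, and suppose that $\sigma_*(t)$ and $\sigma_*(t+s)$ both lie within $\eps$ of $\tau$, where $0\le t<t+s\le1$. We claim that
$$s\le C\eps/d_\tau.$$
This is clear if $s\le4\eps$, so assume that $s>4\eps$. The unit vector at $x$ pointing towards $y$ is $\exp_x^{-1}y/\dist(x,y)$. When $\dist(x,y)=s$ and the two points are moved by at most $\eps$, it changes by at most $C\eps/s$. So $\dot\sigma_*(t)$ is within $C\eps/s$ of a unit vector tangent to $\tau$. Now (ii) gives $d_\tau\le C\eps/s$, as claimed.

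It follows that
$$ \int_0^1\log^+\frac{1}{\dist(\sigma_*(t),\tau)}\,dt\le\int_0^\infty\min\Big(1,\frac{Ce^{-u}}{d_\tau}\Big)du\le\log^+\frac1{d_\tau}+C .$$
Sum over $\tau$ and apply Lemma \ref{LmStrand}. The lemma holds at any point where the sum does not exceed its average.
\end{proof}

\subsection{Proof of Proposition \ref{PrPoly}.}
Let $\gamma_i$ be the closed geodesic covered by $\sigma_*$, and let $p\in M$ be the projection of $\tilde p$. Near $p$, some $\dim M$ of the coordinates $x_1,\dots,x_N$ form a chart $y$ on $M$. By compactness we can choose the chart so that its size, its distortion, and the bounds for the holomorphic extension of the metric are all uniform. We translate $y$ so that $y(p)=0$.

Geodesics solve an analytic differential equation with uniform bounds. Hence there are uniform constants $\rho,r>0$ with the following properties. First, $r$ is smaller than the injectivity radius and than $1$, and $|y|\le\rho/2$ on $B(p,r)$. Second, let $\tau$ be any geodesic arc crossing $B(p,r)$. After an orthogonal change of the coordinates $y=(y_1,y')$, the arc lies on a graph $y'=\psi(y_1)$. Here $\psi$ is holomorphic and uniformly bounded for $|y_1|<\rho$, and the real part of the graph is a piece of the same geodesic.

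Given such an arc, choose a real unit vector $e$ parallel to $\psi(0)$ and put
$$ F_\tau(y)=c\,\langle e,\,y'-\psi(y_1)\rangle, $$
where the pairing is bilinear and $c$ is a small uniform constant. This function is real at real points and vanishes on the arc. It is holomorphic and bounded by $1$ in the complex ball $|y|<\rho$. Moreover $|F_\tau(0)|\ge c\dist(\tilde p,\tau)$, where we identify the arc with the corresponding lift through $B(\tilde p,r)$.

Let $F$ be the product of the functions $F_\tau$ over all the arcs in which the geodesics $\gamma_j$, $j\neq i$, cross $B(p,r)$. There are at most $CL$ such arcs. So $|F|\le1$ for $|y|<\rho$, and Lemma \ref{LmPoint} gives
\begin{equation}\label{EqF0}
|F(0)|\ge e^{-CL\log L}.
\end{equation}

Let $F_D$ be the sum of the homogeneous terms of degree less than $D$ in the Taylor series of $F$. It is a real polynomial in $y$, and hence in $x$. By the Cauchy estimates on complex lines through $0$, the term of degree $k$ is bounded by $(|y|/\rho)^k$. Therefore
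\begin{equation}\label{EqTaylor}
|F-F_D|\le2^{1-D}\ \text{ on }B(p,r),\qquad |F_D|\le C^D\ \text{ on the unit polydisc.}
\end{equation}
Now define
$$ P(x)=F_D(x)\,\big(1-|x-p|^2\big)^{KD}, $$
where $K$ is a large integer constant. Property (a) is immediate.

On $M$ the second factor takes values in $[0,1]$. On $M\setminus B(p,r)$ it is at most $e^{-cKD}$, so we can fix $K$ such that $|P|\le2^{-D}$ there. Inside $B(p,r)$ the function $F$ vanishes on $\gamma_j$ for $j\ne i$, and \eqref{EqTaylor} gives $|P|\le2^{1-D}$ on these geodesics. This proves (b).

Finally, $F$ is uniformly Lipschitz on $B(p,r)$. Consider the arc of $\gamma_i$ which starts at $p$ and has length $c|F(0)|/\sqrt D$, with $c$ small. On this arc $|F|\ge|F(0)|/2$, and the second factor of $P$ is at least $1/2$. If $D\ge CL\log L$ with $C$ large, then \eqref{EqF0} and \eqref{EqTaylor} give $|P|\ge|F(0)|/8$ on the arc. Hence
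$$ \int_{\gamma_i}P^2\,ds\ge c|F(0)|^3/\sqrt D, $$
and (c) follows from \eqref{EqF0}. \qed

\section{Analytic metrics with small gaps}\label{ScBaire}

Let $\cN$ be the space of negatively curved analytic metrics from Remark \ref{RmSpace}.

\begin{theorem}\label{ThBaire}
Let $\Phi$ be any positive continuous function. For a residual set of $g\in\cN$ there are pairs of primitive closed geodesics whose lengths $l_j,l_j'$ tend to infinity and satisfy
$$ 0<|l_j-l_j'|<\Phi(\max(l_j,l_j')).$$
\end{theorem}

We need a standard family of closed geodesics. If $a\in\Gamma$ is nontrivial, we denote by $a^+$ and $a^-$ the attracting and repelling endpoints of its axis.

\begin{lemma}\label{LmHom}
Let $a\in\Gamma$ be nontrivial, and suppose that $u\in\Gamma$ does not preserve its axis $A$. Then $a^ku$ is primitive for large $k$. For each $g\in\cN$ we have $\ell_g(a^ku)=k\ell_g(a)+O(1)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThBaire}]
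The set of metrics having one such pair, with both lengths greater than $j$, is open. We must show that it is dense.

Let $g\in\cN$, and let $a,b\in\Gamma$ represent distinct primitive closed geodesics. Take a continuous function which is nonnegative, vanishes on $b$, and is positive somewhere on $a$. Approximate it by a polynomial $P$, and put $g_t=g+tPq$. If the approximation is good, the first variation formula shows that $\ell_{g_t}(a)/\ell_{g_t}(b)$ has positive derivative at $t=0$.

So for any small $t_1>0$ there is a rational number $k'/k$ with
$$ \frac{\ell_{g_0}(a)}{\ell_{g_0}(b)}<\frac{k'}{k}<\frac{\ell_{g_{t_1}}(a)}{\ell_{g_{t_1}}(b)} .$$
Choose $u$ and $u'$ which do not preserve the axes of $a$ and $b$ respectively. By Lemma \ref{LmHom}, for large $n$ the classes $a^{nk}u$ and $b^{nk'}u'$ are primitive and longer than $j$. By the same lemma, the difference of their lengths is negative at $t=0$ and positive at $t=t_1$. Hence this difference takes arbitrarily small nonzero values on $[0,t_1]$. Since $t_1$ is arbitrarily small, density follows.
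\end{proof}

\begin{proof}[Proof of Lemma \ref{LmHom}]
The axes $A$ and $u^{-1}A$ have no common endpoint. By the north--south dynamics of $a$ on the boundary, the attracting and repelling points of $a^ku$ tend to $a^+$ and $u^{-1}a^-$. So the axis of $a^ku$ converges to the geodesic $H$ joining these two points. This geodesic shares exactly one endpoint with $A$, so it is not a lift of a closed geodesic.

Fix a vector $w$ tangent to $H$. Choose a neighborhood $V$ of the closed orbit of $a$ in the unit tangent bundle of $M$, such that $\overline V$ misses the projection of $w$. Choose vectors $w_k\to w$ tangent to the axis of $a^ku$, with base points $p_k$. The segment $[p_k,a^kup_k]$ is one period of that axis. Its endpoints stay within bounded distance of $A$, so its length is $k\ell_g(a)+O(1)$. Apart from two end pieces of bounded length, its tangent vectors project into $V$.

If $a^ku$ were a proper power, the projection of $w_k$ would recur at a time between one third and one half of the period. For large $k$ this is impossible, because that projection is not in $V$.
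\end{proof}

\section{Surfaces with the widest gaps}\label{ScWide}

In this section $M$ is a closed orientable surface with a $C^\infty$ metric of negative curvature, and $h$ is the entropy of its geodesic flow. The \emph{exponent} of a closed geodesic of length $T$ is the number $\lambda>0$ such that $\mu=e^{\lambda T}$ is the expanding eigenvalue of its Poincar\'e map.

\begin{theorem}\label{ThWide}
(a) If \eqref{separation} holds, then $\beta\ge\lambda/2$ for the exponent $\lambda$ of every closed geodesic.

(b) Suppose that the curvature is not constant. Then there are $\delta>0$ and arbitrarily large $L$ such that at least $\delta L$ distinct elements of $\Lsp(M)$ lie within $e^{-(h/2+\delta)L}$ of $L$.
\end{theorem}

Bogachev \cite[Theorem 1.4(1)]{Bog} proved that a lattice in $PSL_2(\reals)$ is derived from a quaternion algebra if and only if its length spectrum satisfies \eqref{separation} with $\beta=1/2$. In curvature $-1$ we have $h=1$. Combining this with Theorem \ref{ThWide}(b) gives

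\begin{corollary}\label{CrWide}
The surface $M$ satisfies \eqref{separation} with $\beta=h/2$ if and only if it is homothetic to a hyperbolic surface derived from a quaternion algebra.
\end{corollary}

\begin{remark}
For a hyperbolic surface, bounded clustering \cite{LS} means that the intervals $[L,L+e^{-hL/2}]$ contain a bounded number of distinct lengths. By Theorem \ref{ThWide}(b), this condition forces constant curvature. So Sarnak's conjecture that bounded clustering implies arithmeticity \cite{Sa} is equivalent, for closed orientable surfaces, to the same statement in variable negative curvature. A solution in constant curvature is announced in \cite{Bog}.
\end{remark}

The proof uses closed geodesics which follow a homoclinic loop twice. Expansions of lengths along homoclinic loops are familiar from work on the marked length spectrum, see e.g.\ \cite{BDKL}. The quantity $e_k$ below is a version of Otal's cross ratio \cite{Ot}.

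Let $a\in\Gamma$ have axis $A$, length $T$ and exponent $\lambda$. Fix $o\in A$ and let
$$b_\pm(p)=\lim_{k\to\infty}\big(\dist(p,a^{\pm k}o)-kT\big)$$
be the Busemann functions of $a^\pm$. Put
$$ e_k(p,p')=\dist(p,a^kp')-kT-b_+(p)-b_-(p').$$

\begin{lemma}\label{LmCross}
Let $K,K'\subset\tM$ be compact connected sets disjoint from $A$. There are $C$ and a sign $\epsilon=\pm1$ such that for all large $k$
$$ C^{-1}\mu^{-k}\le\epsilon\, e_k\le C\mu^{-k}\quad\text{on }K\times K'.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThWide}]
Choose $u\in\Gamma$ which does not preserve $A$. Let $H$ be the geodesic from $u^{-1}a^-$ to $a^+$. It is asymptotic to $A$ and to $u^{-1}A$, and it is different from both, so it meets neither. Fix $p_*\in H$ and a small closed ball $K$ around $p_*$ such that $K$ and $uK$ are disjoint from $A$.

The function $W(p)=b_+(p)+b_-(up)$ is a sum of Busemann functions of the two endpoints of $H$. It is convex and its gradient vanishes on $H$. So it attains its minimum $W_0$ at $p_*$.

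Consider $w=a^kua^lu$, where $k\le l$ and $k$ is large. We claim that
\begin{equation}\label{EqMin}
\ell(w)=\min_{p_1,p_2\in K}\big[\dist(p_1,a^kup_2)+\dist(p_2,a^lup_1)\big].
\end{equation}
By the triangle inequality the bracket is at least $\dist(p_1,wp_1)\ge\ell(w)$. To get equality, note that as $k\to\infty$ the oriented axes of $w$ and of its conjugate $w'=a^lua^ku$ both converge to $H$, as in the proof of Lemma \ref{LmHom}. Take $p_1\in K$ on the axis of $w$ and $p_2\in K$ on the axis of $w'$. Then $a^kup_2$ lies on the axis of $w$. It lies ahead of $p_1$, because it tends to $a^+$. In the same way $a^lup_1$ lies on the axis of $w'$ ahead of $p_2$. Hence $a^kup_2$ is between $p_1$ and $wp_1$, and \eqref{EqMin} follows.

Put $R_{k,l}=\ell(w)-(k+l)T-2W_0$. By \eqref{EqMin}, $R_{k,l}$ is the minimum over $K\times K$ of
$$ \big(W(p_1)-W_0\big)+\big(W(p_2)-W_0\big)+e_k(p_1,up_2)+e_l(p_2,up_1).$$
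The first two terms are nonnegative and vanish at $(p_*,p_*)$. So $R_{k,l}$ lies between two values of the sum of the last two terms. Lemma \ref{LmCross}, applied to $K$ and $uK$, gives
\begin{equation}\label{EqR}
C^{-1}\mu^{-k}\le\epsilon R_{k,l}\le2C\mu^{-k}.
\end{equation}

Now let $k+l=2s$ with $s$ large, and put $L=2sT+2W_0$. Fix an integer $k_0$ with $\mu^{k_0}>2C^2$. By \eqref{EqR}, values of $k\le s$ which differ by at least $k_0$ give different lengths $L+R_{k,2s-k}$. Taking $k=s$ and $k=s-k_0$ we obtain a nonzero gap of size $O(\mu^{-s})=O(e^{-\lambda L/2})$. This proves (a).

For (b) we first show that some closed geodesic has $\lambda>h$. Let $\psi$ be the infinitesimal expansion rate along the unstable direction, so that $\lambda$ is the mean of $\psi$ over the closed orbit. Suppose that $\lambda\le h$ for all closed geodesics. They equidistribute with respect to the measure of maximal entropy $\nu$ \cite{Bow}, so $h-\int\psi\,d\nu\ge0$. The potential $-\psi$ has pressure $0$, and its unique equilibrium state is the Liouville measure \cite{BR}. Hence $\nu$ is the Liouville measure. By Katok's theorem \cite{Ka} this happens only in constant curvature.

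Choose $a$ with $\lambda>h$, and fix $\lambda'$ with $h<\lambda'<\lambda$. Let $k$ run over the multiples of $k_0$ in $[\lambda's/\lambda,\,s]$. By \eqref{EqR} we obtain at least $cL$ distinct lengths within $Ce^{-\lambda'L/2}$ of $L$. This proves (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{LmCross}]
Let $p(s)$ and $p'(t)$, $0\le s,t\le1$, be the perpendiculars from $A$ to $p\in K$ and to $p'\in K'$, with $p(0),p'(0)\in A$. The Busemann terms cancel in the following alternating sum, so
\begin{multline}\label{EqFour}
e_k(p,p')-e_k(p(0),p')-e_k(p,p'(0))+e_k(p(0),p'(0))\\
=\int_0^1\!\!\int_0^1\partial_s\partial_t\dist\big(p(s),a^kp'(t)\big)\,ds\,dt .
\end{multline}
By the second variation formula the integrand equals
$$-\frac{\langle\dot p(s),n_0\rangle\,\langle a^k\dot p'(t),n_1\rangle}{J}.$$
Here $n_0$ and $n_1$ are the left unit normals at the two ends of the segment from $p(s)$ to $a^kp'(t)$. The number $J$ is the value at the far end of the scalar Jacobi field with initial value $0$ and initial derivative $1$.

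As $k\to\infty$, the direction of the segment at $p(s)$ tends to the direction towards $a^+$. This direction is never parallel to $\dot p(s)$. So the first scalar product is bounded away from $0$ and $\infty$, and its sign depends only on the side of $A$ containing $K$. The same applies to the second scalar product and $K'$.

The segment has length $kT+O(1)$, and its distance to $A$ decays exponentially away from its ends. So the curvature along it differs from the curvature along $A$ by a function with bounded integral. Comparing the corresponding Riccati equations gives the usual distortion bound $C^{-1}\mu^k\le J\le C\mu^k$. Thus the right hand side of \eqref{EqFour} has a fixed sign and is comparable to $\mu^{-k}$.

It remains to check that $e_k=O(\mu^{-2k})$ when one of its two arguments lies on $A$. By symmetry we may assume that $p'\in A$. Put $z=a^kp'$. Since $b_++b_-=0$ on $A$,
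$$e_k(p,p')=\dist(p,z)-\big(b_+(p)-b_+(z)\big)=\dist(p,z)-\dist(p,z'),$$
where $z'$ is the point of the ray from $p$ to $a^+$ with $b_+(z')=b_+(z)$. By the same distortion bound, the horocyclic arc from $z'$ to $z$ has length $O(\mu^{-k})$. Along this arc the function $\dist(p,\cdot)$ has bounded second derivative and a critical point at $z'$. Hence $e_k(p,p')=O(\mu^{-2k})$.
\end{proof}

\section{Open problems.}

(1) Does \eqref{separation} hold for almost every analytic metric? In our proof the logarithm comes only from the number of steps in Lemma \ref{LmStrand}. Geodesics coded by Sturmian words suggest that this lemma is sharp. If so, one would have to use the signs of the coefficients $n_j$, and not only the positions of the strands.

(2) The question whether almost every hyperbolic surface satisfies \eqref{separation} remains open. Our method does not reach it, since Lemma \ref{LmGrad} uses a number of parameters which grows with the length.

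(3) It would be interesting to strengthen Theorem \ref{ThWide} to a counting statement. Does every surface of nonconstant negative curvature have at least $e^{(h/2+\delta)L}$ distinct lengths below $L$, for some $\delta>0$ and all large $L$?

\end{document}
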